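\documentclass[12pt]{article}
\usepackage{enumerate}
\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\St}{\mathfrak{S}}

\begin{document}
\title{Strong converse for the entanglement cost of mixed states and its applications}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The strong converse for the entanglement cost is proved: when $n$ copies of a bipartite state are prepared by local operations and classical communication at any rate below the cost, the fidelity decays exponentially in $n$. This holds for all finite dimensional states and for all infinite dimensional states with at least one finite marginal entropy.

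The proof rests on approximating states by decompositions into vectors of bounded Schmidt rank. It shows that an arbitrarily correlated state of $n$ pairs costs at least $n$ times as much as its average one-pair marginal.

Applications to almost i.i.d.\ sources and to the classical capacity of quantum channels are given.
\end{abstract}

\tableofcontents

\section{Introduction}

A coding theorem identifies the best rate at which a task can be performed with vanishing error. It leaves open whether a better rate becomes available when a fixed error is tolerated. The strong converse is the assertion that it does not.

For entanglement dilution, that is, preparation of $\rho^{\otimes n}$ from a maximally entangled state by local operations and classical communication (LOCC), the best rate is the entanglement cost $E_C(\rho)$. Hayden, Horodecki and Terhal \cite{HHT} proved that it equals the regularized entanglement of formation. Yamasaki, Kuroiwa, Hayden and Lami \cite{YKHL} extended this to infinite dimensional states with a finite marginal entropy. Both converse proofs use continuity bounds, and at rates slightly below $E_C(\rho)$ they show only that the error does not tend to zero. For pure states the strong converse follows from the law of large numbers (see \cite[Ch.~8]{Hay}). For mixed states the one-shot cost is characterized in \cite{BD}, and the decay of the error at rates above the cost is considered in \cite{MR}. The strong converse for general mixed states has, to our knowledge, remained open. An obstacle is nonadditivity of the entanglement of formation \cite{Shor,Has}, which leaves the optimal decompositions of $\rho^{\otimes n}$ without any known structure.

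Here we prove the strong converse, with exponential decay of the fidelity, for all states covered by \cite{HHT,YKHL} (Theorem \ref{main}). It is derived from the inequality
\begin{equation}\label{intro}
E_C(\omega)\geq n\,E_C\Bigl(\frac1n\sum_{i=1}^n\omega_{A_iB_i}\Bigr),
\end{equation}
in which $\omega$ is an arbitrary state of $n$ pairs $A_1B_1,\dots,A_nB_n$ (Theorem \ref{marginal}).

Part of our proof resembles an idea of Shirokov \cite{Sh}: an entropic function can be studied through decompositions of a state into components of rank at most $k$, provided the defect of this approximation is under control. In \cite{Sh} this gives continuity conditions. We impose the rank bound on the marginals of the components, let $k$ grow exponentially with the number of copies, and measure the defect by the discarded weight. A perturbation of size $\eta$ then produces a defect of order $\eta^2$, which is negligible against a gain of order $\eta$. Finite rank approximation in its original role, as a tool for proving continuity, is used to pass to infinite dimensions.

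Section 2 fixes notations. The approximation is described in Section 3, and inequality (\ref{intro}) is obtained in Section 4. Section 5 contains the strong converse. In Section 6 we show that the cost is insensitive to a sublinear number of defects in the sense of \cite{MSR}, and we prove the regularized form of the Matsumoto--Shimono--Winter formula \cite{MSW}. One technical proof is deferred to the Appendix.

\section{Basic notations}

Let $\HH=\HH_A\otimes\HH_B$, where both factors are separable Hilbert spaces, and let $\St(\HH)$ be the set of density operators on $\HH$. The von Neumann entropy is $H(\rho)=-\Tr\rho\ln\rho$, and all rates are measured in nats. Put
$$
\St_*=\{\rho\in\St(\HH)\,|\,\min\{H(\rho_A),H(\rho_B)\}<+\infty\}.
$$
The space $\HH^{\otimes n}$ is always split as $A_1\dots A_n$ against $B_1\dots B_n$. For a state $\omega$ on $\HH^{\otimes n}$ and an operator $W$ on $\HH$ we write
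$$
\bar\omega=\frac1n\sum_{i=1}^n\omega_{A_iB_i},\qquad
W_n=\sum_{i=1}^n I^{\otimes(i-1)}\otimes W\otimes I^{\otimes(n-i)},
$$
so that $\Tr W_n\omega=n\Tr W\bar\omega$.

A \emph{decomposition} of a state $\tau$ is a countable family of vectors $\{\psi_j\}$, not normalized and possibly zero, such that $\tau=\sum_j|\psi_j\rangle\langle\psi_j|$. For $\psi\neq0$ let $E(\psi)$ be the entropy of the $A$-marginal of $\psi/\|\psi\|$. The entanglement of formation \cite{BDSW} and its regularization are\footnote{Continuous decompositions give the same function $E_F$ \cite{MSZ}.}
$$
E_F(\tau)=\inf_{\{\psi_j\}}\sum_j\|\psi_j\|^2E(\psi_j),\qquad
E_C(\tau)=\lim_{n\rightarrow+\infty}\frac1nE_F(\tau^{\otimes n}).
$$
The function $E_F$ is convex, subadditive on tensor products and nonincreasing under local channels, and $E_C(\tau)\leq E_F(\tau)\leq H(\tau_A)$. If the marginals of $\tau$ have finite rank, the infimum is attained at a finite decomposition.

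For real $k\geq1$ let $\mathfrak{M}_k$ be the closed convex hull of the pure states of Schmidt rank at most $k$, i.e.\ the set of states of Schmidt number at most $k$ \cite{TH}. With the fidelity $F(\rho,\sigma)=\|\rho^{1/2}\sigma^{1/2}\|_1^2$, define
$$
F_n(\rho,k)=\sup\{F(\rho^{\otimes n},\sigma)\,|\,\sigma\in\mathfrak{M}_k\subseteq\St(\HH^{\otimes n})\}.
$$
Product operators do not increase the Schmidt rank. Hence LOCC channels, separable channels and their limits map a maximally entangled state of rank at most $k$ into $\mathfrak{M}_k$, and $F_n(\rho,k)$ bounds the fidelity of every dilution protocol consuming such a state.

By \cite{HHT,YKHL}, for $\rho\in\St_*$ the number $E_C(\rho)$ is the infimum of the rates at which LOCC dilution is possible with fidelity tending to one. We need this theorem only to interpret our results.

The Bures distance $\beta(\tau,\tau')$ is the least norm distance between purifying vectors of $\tau$ and $\tau'$. In finite dimensions Uhlmann's theorem can be stated as follows: for any decomposition $\{\psi'_j\}_{j=1}^{+\infty}$ of $\tau'$ there is a decomposition $\{\psi_j\}_{j=1}^{+\infty}$ of $\tau$ such that
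\begin{equation}\label{uhl}
\sum_j\|\psi_j-\psi'_j\|^2=\beta^2(\tau,\tau').
\end{equation}

\textbf{Note:} In Sections 3 and 4 all Hilbert spaces are finite dimensional.

\section{Approximation by vectors of bounded Schmidt rank}

For a state $\tau$ and real $k\geq1$ consider the \emph{defect of order $k$}
\begin{equation}\label{defect}
\delta_k(\tau)=\inf\sum_j\|\psi_j-\varphi_j\|^2,
\end{equation}
where $\{\psi_j\}$ runs over the decompositions of $\tau$ and the $\varphi_j$ run over vectors of Schmidt rank at most $k$.\footnote{This is the convex roof of one of Vidal's monotones \cite{Vid}. Closely related quantities describe the one-shot cost in \cite{BD}.}

Let $P_j$ be the projector onto the support of the $A$-marginal of $\varphi_j$. Replacing $\varphi_j$ by $(P_j\otimes I)\psi_j$ does not increase the sum. So we may assume, whenever convenient, that
\begin{equation}\label{proj}
\varphi_j=(P_j\otimes I)\psi_j,\qquad \mathrm{rank}\,P_j\leq k.
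\end{equation}

We first collect some elementary properties of the defect.

\begin{lemma}\label{prop}
\begin{enumerate}[A)]
\item The function $\delta_k$ is convex with respect to countable mixtures and invariant under local unitaries, and
$$\sqrt{\delta_k(\tau)}\leq\sqrt{\delta_k(\tau')}+\beta(\tau,\tau').$$
\item $\delta_{kl}(\tau\otimes\tau')\leq\delta_k(\tau)+\delta_l(\tau')$ for states $\tau,\tau'$ of any two bipartite systems.
\item If $R>E_C(\tau)$ then $\delta_{e^{MR}}(\tau^{\otimes M})$ tends to zero exponentially as $M\rightarrow+\infty$.
\end{enumerate}
\end{lemma}

\textbf{Proof.} A) A decomposition of a mixture is obtained by rescaling and joining decompositions of its components. This gives convexity. Invariance is clear. The inequality follows from (\ref{uhl}) and the triangle inequality.

B) Use product decompositions, representation (\ref{proj}) and the operator inequality
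$I-P\otimes P'\leq(I-P)\otimes I+I\otimes(I-P')$.

C) Choose $l$ and $R'<R$ with $E_F(\tau^{\otimes l})<lR'$. Take a finite optimal decomposition $\{\psi_j\}$ of $\tau^{\otimes l}$, and let $\lambda_{ji}$ be the positive eigenvalues of the $A$-marginal of $\psi_j/\|\psi_j\|$. The random variable $\xi$ equal to $-\ln\lambda_{ji}$ with probability $\|\psi_j\|^2\lambda_{ji}$ is bounded and has mean $E_F(\tau^{\otimes l})$.

In each vector of the product decomposition of $\tau^{\otimes lq}$ keep the Schmidt terms of relative weight at least $e^{-lqR'}$. There are at most $e^{lqR'}$ of them. The total discarded weight is the probability that a sum of $q$ independent copies of $\xi$ exceeds $lqR'$, which is exponentially small by Hoeffding's inequality.

For $M=lq+r$ with $0\leq r<l$, apply B, noting that $\delta_k(\tau^{\otimes r})=0$ for $k=(\dim\HH_A)^l$. This constant factor in the rank is absorbed for large $M$, since $R'<R$. $\square$\medskip

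The defect controls the entanglement of formation in the following way.

\begin{proposition}\label{rank}
For any state $\tau$ and any $k\geq1$,
$$
E_F(\tau)\leq\ln(2k)+\delta_k(\tau)\ln\dim\HH_A.
$$
\end{proposition}

\textbf{Proof.} Take $\psi_j\neq0$ and $\varphi_j$ as in (\ref{proj}), and put $t_j=\|\psi_j-\varphi_j\|^2/\|\psi_j\|^2$. Pinching the $A$-marginal of $\psi_j/\|\psi_j\|$ by $P_j$ and $I-P_j$ does not decrease its entropy. The two resulting blocks have traces $1-t_j$ and $t_j$. Therefore
$$
E(\psi_j)\leq\ln2+(1-t_j)\ln k+t_j\ln\dim\HH_A.
$$
Multiply by $\|\psi_j\|^2$, sum over $j$ and take the infimum. $\square$

\begin{remark}\rm
If $\tau$ lies at Bures distance $\beta$ from $\mathfrak{M}_k$, then the logarithm of the dimension enters Proposition \ref{rank} with the coefficient $\beta^2$. In the general continuity bounds for $E_F$ \cite{Nie,Win} the coefficient is at least of first order in $\beta$. The proof of Theorem \ref{marginal} depends on this difference.
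\end{remark}

\section{Some implications of permutation symmetry}

Let $\Sym$ denote averaging of an operator on $\HH^{\otimes N}$ over all permutations of the $N$ factors. For a state $\omega$ on $\HH^{\otimes n}$ with $\bar\omega=\rho$, and for $nm\leq N$, put
$$
\sigma_{N,m}=\Sym\bigl(\omega^{\otimes m}\otimes\rho^{\otimes(N-nm)}\bigr).
$$
The next proposition shows that this state is close to $\rho^{\otimes N}$ even when $m$ is proportional to $N$.

\begin{proposition}\label{mix}
There is a constant $c\geq n$, depending only on $\omega$, such that
$$
\beta(\sigma_{N,m},\rho^{\otimes N})\leq 2cm/N\qquad\textit{whenever}\quad cm/N\leq1/2.
$$
\end{proposition}

\begin{remark}\rm
Adding systems and permuting at random is also the basis of Lami's blurring \cite{Lami}, where a small i.i.d.\ portion is added to a large correlated state. Here the proportions are reversed. The estimate uses Hoeffding's decomposition \cite{Hoe}. Dimension-free estimates for randomly permuted classical product distributions were obtained by Han and Niles-Weed \cite{HNW}.
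\end{remark}

\textbf{Proof.} Symmetrizing $\omega$ does not change $\sigma_{N,m}$, so we assume that every one-pair marginal of $\omega$ equals $\rho$. Then $\omega$ is supported by $(\mathrm{supp}\,\rho)^{\otimes n}$. The assertion does not involve the splitting into $A$ and $B$, so we may replace $\HH$ by $\mathrm{supp}\,\rho$ and regard $\rho$ as invertible. Define a Hermitian operator $D$ by
$$
\omega=(\rho^{1/2})^{\otimes n}(I+D)(\rho^{1/2})^{\otimes n}.
$$

Let $\mathbb{E}_i(Z)=\Tr_i[\rho_i^{1/2}Z\rho_i^{1/2}]\otimes I_i$, where the index $i$ refers to the $i$-th factor. These maps are commuting idempotents. They preserve expectations in tensor powers of $\rho$, and $\mathbb{E}_i(YZ)=Y\mathbb{E}_i(Z)$ if $Y$ acts trivially on the $i$-th factor. We have
$$
D=\sum_{S\subseteq\{1,\dots,n\}}D_S,\qquad
D_S=\prod_{i\in S}(\mathrm{Id}-\mathbb{E}_i)\prod_{i\notin S}\mathbb{E}_i\,(D).
$$
The operator $D_S$ acts trivially outside $S$, and $\mathbb{E}_i(D_S)=0$ for $i\in S$. The assumption on the marginals means that $\prod_{j\neq i}\mathbb{E}_j(D)=0$ for every $i$. Hence
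\begin{equation}\label{two}
D_S=0\quad\textrm{if}\quad|S|\leq1.
\end{equation}
Put $a=\sum_S\|D_S\|$ and $c=n\max\{1,ea\}$.

Let $u=(\rho^{1/2})^{\otimes N}$. Expanding $(I+D)^{\otimes m}$ we obtain
\begin{equation}\label{expand}
\sigma_{N,m}=u(I+X)u,\qquad X=\sum_{r=1}^m\binom{m}{r}\Sym(D^{\otimes r}\otimes I).
\end{equation}
We estimate $X$ in the norm $\|\cdot\|_\rho$ of the permutation invariant inner product $\langle Y,Z\rangle=\Tr\rho^{\otimes N}Y^*Z$.

Consider a nonzero term $Z=D_{S_1}\otimes\dots\otimes D_{S_r}\otimes I$ of $D^{\otimes r}\otimes I$. It acts trivially outside a set $T$ of $q=\sum_j|S_j|$ factors, and $\mathbb{E}_i(Z)=0$ for $i\in T$. By (\ref{two}) we have $2r\leq q\leq nr\leq N$.

Let $Z^\pi$ be the image of $Z$ under a permutation $\pi$. If there is $i\in\pi(T)\setminus T$, then $\mathbb{E}_i(Z^*Z^\pi)=Z^*\mathbb{E}_i(Z^\pi)=0$, and so $\langle Z,Z^\pi\rangle=0$. Thus only the permutations with $\pi(T)=T$ contribute to the sum below, and
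$$
\|\Sym Z\|_\rho^2=\frac1{N!}\sum_\pi\langle Z,Z^\pi\rangle
\leq\|Z\|^2\binom{N}{q}^{-1}
\leq\|Z\|^2\Bigl(\frac qN\Bigr)^{q}
\leq\|Z\|^2\Bigl(\frac{nr}N\Bigr)^{2r}.
$$
Summing over $S_1,\dots,S_r$ gives $\|\Sym(D^{\otimes r}\otimes I)\|_\rho\leq(anr/N)^r$. Since $\binom mr\leq(em/r)^r$, it follows that
\begin{equation}\label{X}
\|X\|_\rho\leq\sum_{r\geq1}\Bigl(\frac{eanm}{N}\Bigr)^r\leq\frac{2cm}{N}.
\end{equation}

By (\ref{expand}) the operator $I+X$ is positive. Put $v=u(I+X)^{1/2}$. Then $uu^*=\rho^{\otimes N}$ and $vv^*=\sigma_{N,m}$, so $u$ and $v$, regarded as vectors of the Hilbert--Schmidt space, purify these two states. As $|\sqrt{1+x}-1|\leq|x|$ for $x\geq-1$,
$$
\beta(\sigma_{N,m},\rho^{\otimes N})\leq\|v-u\|_2=\|(I+X)^{1/2}-I\|_\rho\leq\|X\|_\rho.
$$
It remains to use (\ref{X}). $\square$\medskip

Propositions \ref{rank} and \ref{mix} lead to the basic inequality.

\begin{theorem}\label{marginal}
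If $\dim\HH<+\infty$, then $E_C(\omega)\geq nE_C(\bar\omega)$ for every $n$ and every state $\omega$ on $\HH^{\otimes n}$.
\end{theorem}

\begin{remark}\rm
One cannot put $E_F$ on the right-hand side, because $E_C\neq E_F$ \cite{Shor,Has}. For two qubits $E_C=E_F$, and a sharp lower bound on the cost in terms of disjoint pairs was recently proved in \cite{Dong}. The scheme of the proof below, in which an optimal rate would be improved if the assertion failed, resembles the one used by Hayashi and Yamasaki for the generalized quantum Stein lemma \cite{HY}.
\end{remark}

\textbf{Proof.} Let $\rho=\bar\omega$ and $d=\dim\HH_A$, and let $c$ be the constant of Proposition \ref{mix}. Fix $\eta\in(0,1/(2c)]$, $R_1>E_C(\omega)$ and $R_2>E_C(\rho)$. For each $N$ put
$$
m=\lfloor\eta N\rfloor,\qquad k=\exp\bigl(mR_1+(N-nm)R_2\bigr).
$$
Both $m$ and $N-nm\geq N/2$ tend to infinity with $N$. By Lemma \ref{prop}B,C,
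$$
\lim_{N\rightarrow+\infty}\delta_k\bigl(\omega^{\otimes m}\otimes\rho^{\otimes(N-nm)}\bigr)=0.
$$
A permutation of the pairs is a local unitary. Hence $\delta_k(\sigma_{N,m})\rightarrow0$ by Lemma \ref{prop}A. The same lemma and Proposition \ref{mix} now give
$$
\limsup_{N\rightarrow+\infty}\delta_k(\rho^{\otimes N})\leq4c^2\eta^2.
$$
Apply Proposition \ref{rank} to $\rho^{\otimes N}$, divide by $N$ and pass to the limit:
$$
E_C(\rho)\leq\eta R_1+(1-n\eta)R_2+4c^2\eta^2\ln d.
$$
Letting $R_1\rightarrow E_C(\omega)$ and $R_2\rightarrow E_C(\rho)$, rearranging and dividing by $\eta$, we get
$$
nE_C(\rho)\leq E_C(\omega)+4c^2\eta\ln d.
$$
Since $c$ does not depend on $\eta$, we may let $\eta\rightarrow0$. $\square$

\section{The strong converse}

From now on $\HH_A$ and $\HH_B$ may be infinite dimensional.

\subsection{Dual representation of the cost}

\begin{definition}\rm
A Hermitian operator $W$ on $\HH$ is called an \emph{additive witness} if it is a finite sum of bounded product operators and
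\begin{equation}\label{wit}
\Tr W_n\omega\leq E_F(\omega)\quad\textrm{for all }n\textrm{ and all }\omega\in\St(\HH^{\otimes n}).
\end{equation}
The set of additive witnesses is denoted $\mathfrak{W}$.
\end{definition}

For $n=1$, condition (\ref{wit}) describes the affine minorants of $E_F$, whose relation to additivity was studied in \cite{AB,Shor}. To construct additive witnesses we need the following semicontinuity property, which is proved in the Appendix.

\begin{proposition}\label{lsc}
Let states $\rho^k$ with marginals of finite rank converge to a state $\rho$, and let $H(\rho^k_A)\rightarrow H(\rho_A)<+\infty$. Then $E_C(\rho)\leq\liminf_kE_C(\rho^k)$.
\end{proposition}

\begin{theorem}\label{dual}
For every $\rho\in\St_*$,
\begin{equation}\label{dual-f}
E_C(\rho)=\sup_{W\in\mathfrak{W}}\Tr W\rho.
\end{equation}
The supremum is attained if $\dim\HH<+\infty$ and $\rho$ has full rank.
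\end{theorem}

\textbf{Proof.} Condition (\ref{wit}) with $\omega=\rho^{\otimes n}$ gives $\Tr W\rho\leq E_C(\rho)$ for $W\in\mathfrak{W}$.

Suppose first that $\dim\HH<+\infty$. By Proposition \ref{lsc} the function $E_C$ is lower semicontinuous on $\St(\HH)$. By Theorem \ref{marginal},
$$
2E_C\Bigl(\frac{\tau+\tau'}2\Bigr)\leq E_C(\tau\otimes\tau')\leq E_C(\tau)+E_C(\tau'),
$$
so it is convex. (Both facts are known in finite dimensions.) Hence $E_C$ is the supremum of its affine minorants $\tau\mapsto\Tr W\tau$, and the supremum is attained at relative interior points of $\St(\HH)$. Every such $W$ is an additive witness, since by Theorem \ref{marginal}
$$
\Tr W_n\omega=n\Tr W\bar\omega\leq nE_C(\bar\omega)\leq E_C(\omega)\leq E_F(\omega).
$$

In the general case we may assume that $H(\rho_A)<+\infty$. Let $P_k$ project onto the first $k$ vectors of an eigenbasis $\{e_i\}$ of $\rho_A$, and consider the channel
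$$
\Lambda^k_A(x)=P_kxP_k+\Tr[(I-P_k)x]\,|e_1\rangle\langle e_1|
$$
with finite dimensional output. Define $\Lambda_B^k$ in the same way and put $\Lambda^k=\Lambda_A^k\otimes\Lambda_B^k$. The states $\rho^k=\Lambda^k(\rho)$ satisfy the assumptions of Proposition \ref{lsc}.

Given $R<E_C(\rho)$, we can therefore find $k$ with $E_C(\rho^k)>R$. By the first part there is an additive witness $W'$ on the output space of $\Lambda^k$ with $\Tr W'\rho^k>R$. The operator $W=(\Lambda^k)^*(W')$ is Hermitian and is a finite sum of bounded product operators. It satisfies $\Tr W\rho>R$ and
$$
\Tr W_n\omega=\Tr W'_n(\Lambda^k)^{\otimes n}(\omega)\leq E_F\bigl((\Lambda^k)^{\otimes n}(\omega)\bigr)\leq E_F(\omega).
$$
Thus $W\in\mathfrak{W}$. $\square$

\subsection{Exponential decay of the fidelity}

Condition (\ref{wit}) bounds only the mean of $W_n$. Since it holds for all states, it can also be applied to exponentially tilted ones. This bounds the moment generating function, as in Herbst's argument \cite[Ch.~5]{Led}.

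\begin{lemma}\label{herbst}
Let $W=\sum_ia_i\otimes b_i$ be an additive witness, and let $g>0$ satisfy $\sum_i\|a_i\|\|b_i\|\leq g$. Then
\begin{equation}\label{mgf}
\Tr\,\sigma e^{sW_n}\leq\exp(s\ln k+gns^2)
\end{equation}
for all $s\geq0$ and all states $\sigma\in\mathfrak{M}_k$ on $\HH^{\otimes n}$.
\end{lemma}

\textbf{Proof.} The left-hand side is affine and continuous in $\sigma$. So it suffices to consider a unit vector $\varphi$ of Schmidt rank at most $k$.

Let $|\psi|_1$ be the sum of the Schmidt coefficients of a vector $\psi$, i.e.\ the trace norm of the corresponding Hilbert--Schmidt operator. Then $|\varphi|_1\leq\sqrt k$ and $|(a\otimes b)\psi|_1\leq\|a\|\|b\||\psi|_1$. It follows that $|W_n\psi|_1\leq gn|\psi|_1$. Summing the exponential series, we see that $\psi_s=e^{sW_n/2}\varphi$ satisfies
$$
|\psi_s|_1^2\leq ke^{gns}.
$$

Put $L(s)=\ln\|\psi_s\|^2=\ln\langle\varphi|e^{sW_n}|\varphi\rangle$. Since $\|W_n\|\leq gn$, we have $L(s)\geq-gns$. By Jensen's inequality $-\sum_i\lambda_i\ln\lambda_i\leq2\ln\sum_i\sqrt{\lambda_i}$ for any probability distribution $\{\lambda_i\}$, that is, $E(\psi)\leq\ln(|\psi|_1^2/\|\psi\|^2)$. Applying (\ref{wit}) to the pure state given by $\psi_s$, we obtain
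$$
L'(s)=\frac{\langle\psi_s|W_n|\psi_s\rangle}{\|\psi_s\|^2}\leq E(\psi_s)\leq\ln k+gns-L(s)\leq\ln k+2gns.
$$
As $L(0)=0$, integration gives (\ref{mgf}). $\square$\medskip

We can now prove the main result.

\begin{theorem}\label{main}
\begin{enumerate}[A)]
\item Let $\rho\in\St_*$ and $0\leq R<E_C(\rho)$. There is $\gamma>0$ such that
$$
F_n(\rho,e^{nR})\leq e^{-\gamma n}\quad\textit{for all }n.
$$
\item Let $\dim\HH<+\infty$ and let $\rho$ have full rank. There is $C>0$, depending only on $\rho$, such that
$$
F_n(\rho,k)\leq\exp\Bigl(-\frac{(nE_C(\rho)-\ln k)^2}{Cn}\Bigr)
$$
for all $n$ and all $k\geq1$ with $\ln k\leq nE_C(\rho)$.
\end{enumerate}
\end{theorem}

\begin{remark}\rm
By part A, the optimal dilution rate equals $E_C(\rho)$ for every prescribed fidelity $f\in(0,1)$, and even for fidelity decaying subexponentially. The same holds for any trace distance less than one, since $\frac12\|\rho-\sigma\|_1\geq1-\sqrt{F(\rho,\sigma)}$. By part B, for a state of full rank, fidelity $f$ requires $\ln k\geq nE_C(\rho)-\sqrt{Cn\ln(1/f)}$.
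\end{remark}

\textbf{Proof.} Let $W$ and $g$ be as in Lemma \ref{herbst}, and put $w=\Tr W\rho$. The spectrum of $W$ lies in $[-g,g]$, so Hoeffding's lemma gives $\Tr\rho e^{-sW}\leq\exp(-sw+g^2s^2/2)$. For $\sigma\in\mathfrak{M}_k$ and $s\geq0$, the inequality $\|YZ\|_1\leq\|Y\|_2\|Z\|_2$ and Lemma \ref{herbst} imply
\begin{align*}
F(\rho^{\otimes n},\sigma)&=\bigl\|(\rho^{\otimes n})^{1/2}e^{-sW_n/2}\,e^{sW_n/2}\sigma^{1/2}\bigr\|_1^2
\leq\bigl(\Tr\rho e^{-sW}\bigr)^n\,\Tr\,\sigma e^{sW_n}\\
&\leq\exp\bigl(-s(nw-\ln k)+ns^2g(g+2)/2\bigr).
\end{align*}
If $\ln k\leq nw$, the choice $s=(nw-\ln k)/(ng(g+2))$ yields
\begin{equation}\label{bound}
F_n(\rho,k)\leq\exp\Bigl(-\frac{(nw-\ln k)^2}{2g(g+2)n}\Bigr).
\end{equation}
By Theorem \ref{dual} we can choose $W$ with $w>R$ in case A, and with $w=E_C(\rho)$ in case B. $\square$

\subsection{Possible generalizations}

The proof of (\ref{bound}) does not use the assumption $\rho\in\St_*$. So for an arbitrary state the fidelity decays exponentially at all rates below $\sup_{W\in\mathfrak{W}}\Tr W\rho$. We do not know whether this threshold is sharp outside $\St_*$, where the coding theorem of \cite{YKHL} is not available either.\smallskip

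\textbf{Question 1.} Does (\ref{dual-f}) hold for states with $H(\rho_A)=H(\rho_B)=+\infty$?

\section{Applications in quantum information theory}

\subsection{Correlated and almost i.i.d.\ sources}

Measurements on single pairs allow one to estimate the average marginal of a source, but they do not show that the pairs are independent. For a lower bound on the cost, independence is not needed.

\begin{corollary}\label{corr}
Let $\omega^n$ be states on $\HH^{\otimes n}$ whose average marginals $\bar\omega^n$ converge to $\rho\in\St_*$. Then
$$
\liminf_{n\rightarrow+\infty}\frac1nE_C(\omega^n)\geq E_C(\rho).
$$
Moreover, (\ref{intro}) holds for every state $\omega$ with $\bar\omega\in\St_*$.
\end{corollary}

\textbf{Proof.} Let $\omega$ be a state on $\HH^{\otimes n}$. Applying (\ref{wit}) to its tensor powers, we get $E_C(\omega)\geq n\Tr W\bar\omega$ for every $W\in\mathfrak{W}$. Since $W$ is bounded, both assertions follow from Theorem \ref{dual}. $\square$\medskip

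The inequality can be strict. For example, in finite dimensions let $A_i$ be maximally entangled with $B_{i+1}$, cyclically in $i$, where $n\geq2$. Then $\bar\omega^n$ is a product state.

Equality does hold for the almost i.i.d.\ states of Mazzola, Sutter and Renner \cite{MSR}, who proved the analogous robustness statement for the squashed entanglement. Say that a state on $\HH^{\otimes n}$ is \emph{almost i.i.d.\ along $\rho$ with $r$ defects} if, for some purification $\theta\in\HH\otimes\HH_E$ of $\rho$, it has an extension supported by the closed span of the vectors having $\theta$ in at least $n-r$ tensor factors.\footnote{The permutation invariance required in \cite{MSR} is not needed here.}

\begin{corollary}\label{aiid}
Let $\dim\HH<+\infty$, and let $\omega^n$ be almost i.i.d.\ along $\rho$ with $r=o(n)$ defects. Then
$$
\lim_{n\rightarrow+\infty}\frac1nE_C(\omega^n)=\lim_{n\rightarrow+\infty}\frac1nE_F(\omega^n)=E_C(\rho).
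$$
\end{corollary}

The new part is the lower estimate. The upper one is a routine consequence of Lemma \ref{prop}C, and we claim no novelty for it.\smallskip

\textbf{Proof.} On the support of the extension, the observable $\sum_i(I-|\theta\rangle\langle\theta|)_i$ does not exceed $r$. Hence $F(\bar\omega^n,\rho)\geq1-r/n$, and Corollary \ref{corr} applies. It remains to show that $\limsup_nE_F(\omega^n)/n\leq E_C(\rho)$.

Let $d=\dim\HH_A$, let $\lambda$ be the least positive eigenvalue of $\rho$, and let $b=\sum_{j\leq r}\binom nj=e^{o(n)}$. We claim that
\begin{equation}\label{def-r}
\delta_{kbd^{2r}}(\omega^n)\leq b^2\lambda^{-r}\delta_k(\rho^{\otimes n})\quad\textrm{for all }k\geq1.
\end{equation}
By convexity of the defect we may assume that the extension is given by a unit vector $\Psi$. It has an orthogonal expansion
$$
\Psi=\sum_{|S|\leq r}\theta^{\otimes S^c}\otimes\Psi_S,\qquad\|\Psi_S\|\leq1.
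$$
After enlarging $\HH_E$ we can write $\HH_E=\HH_0\otimes\HH_1$ and $\theta=\theta_0\otimes|0\rangle$, where $\theta_0\in\HH\otimes\HH_0$ has an invertible marginal on $\HH_0$. Then $\Psi_S=(L_S\otimes I)\theta_0^{\otimes S}$ for an operator $L_S:\HH^{\otimes S}\rightarrow(\HH\otimes\HH_1)^{\otimes S}$ of norm at most $\lambda^{-r/2}$. Extend $L_S$ to $\HH^{\otimes n}$ by appending $|0\rangle$ in the factors outside $S$, and put $L=\sum_SL_S$. Then $\Psi=(L\otimes I)\theta_0^{\otimes n}$ and $\|L\|\leq b\lambda^{-r/2}$.

For an orthonormal basis $\{f\}$ of $\HH_1^{\otimes n}$ put $K_f=(I\otimes\langle f|)L$. We have
$$
\omega^n=\sum_fK_f\rho^{\otimes n}K_f^*,\qquad\sum_fK_f^*K_f=L^*L.
$$
Each $K_f$ is a sum of $b$ operators acting on at most $r$ pairs. So it is a sum of at most $bd^{2r}$ product operators, and it multiplies the Schmidt rank by at most this number. Applying all the $K_f$ to the vectors $\psi_j,\varphi_j$ in definition (\ref{defect}) of $\delta_k(\rho^{\otimes n})$ proves (\ref{def-r}).

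Now take $k=e^{nR}$ with $R>E_C(\rho)$. By Lemma \ref{prop}C the right-hand side of (\ref{def-r}) tends to zero. Proposition \ref{rank} then gives $\limsup_nE_F(\omega^n)/n\leq R$. $\square$

\subsection{The classical capacity of a quantum channel}

Let $\Phi(\rho)=\Tr_BV\rho V^*$ be a channel between finite dimensional systems, where $V:\mathcal{K}\rightarrow\HH_A\otimes\HH_B$ is a Stinespring isometry. Matsumoto, Shimono and Winter \cite{MSW} observed that the Holevo capacity with prescribed average input $\rho$ equals
$$
\chi_\Phi(\rho)=H(\Phi(\rho))-E_F(V\rho V^*).
$$
By the Holevo--Schumacher--Westmoreland theorem (see \cite{Hay}), the classical capacity is
$$
C(\Phi)=\lim_{n\rightarrow+\infty}\frac1n\max_{\omega\in\St(\mathcal{K}^{\otimes n})}\chi_{\Phi^{\otimes n}}(\omega).
$$
Theorem \ref{marginal} allows us to move the maximization outside the limit and to restrict it to one copy.

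\begin{corollary}\label{cap}
For every finite dimensional channel $\Phi$,
$$
C(\Phi)=\max_{\rho\in\St(\mathcal{K})}\bigl[H(\Phi(\rho))-E_C(V\rho V^*)\bigr]
=\max_{\rho\in\St(\mathcal{K})}\,\lim_{n\rightarrow+\infty}\frac1n\chi_{\Phi^{\otimes n}}(\rho^{\otimes n}).
$$
\end{corollary}

\textbf{Proof.} The two maximized expressions coincide and do not exceed $C(\Phi)$. The maximum exists by lower semicontinuity of $E_C$. For any state $\omega$ on $\mathcal{K}^{\otimes n}$ with average marginal $\bar\omega$, subadditivity of the entropy and Theorem \ref{marginal} give
$$
\chi_{\Phi^{\otimes n}}(\omega)\leq n\bigl[H(\Phi(\bar\omega))-E_C(V\bar\omega V^*)\bigr].
$$
This proves the opposite inequality. $\square$\medskip

Thus, although entangled signal states may be necessary \cite{Has}, the capacity is always approached by ensembles whose averages are tensor powers of one fixed state.

\section{Appendix}

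\textbf{The proof of Proposition \ref{lsc}.} We adapt Winter's proof of continuity of $E_C$ in finite dimensions \cite{Win}. The coupling in step 1 is his, and the telescoping in step 3 goes back to Leung and Smith \cite{LS}. In step 2 the dimension bound is replaced by a finite rank approximation.\smallskip

1) Identify vectors of $\HH\otimes\HH_C$, where $\HH_C\cong\HH$, with Hilbert--Schmidt operators $u$ on $\HH$. The marginals of $|u\rangle\langle u|$ are then $uu^*$ and $(u^*u)^{\top}$. Write $\sigma=\rho^k$, and let $\Psi^k$ be the pure state given by $\sigma^{1/2}$.

The operator $\zeta=\rho+(\sigma-\rho)_+$ majorizes both $\rho$ and $\sigma$. Hence there are contractions $K$ and $L$ with $\rho^{1/2}=K\zeta^{1/2}$ and $\sigma^{1/2}=\zeta^{1/2}L$. Put
$$
u=K\zeta^{1/2}L=\rho^{1/2}L=K\sigma^{1/2}.
$$
Then $uu^*\leq\rho$ and $u^*u\leq\sigma$. By the Powers--St{\o}rmer inequality,
$$
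\|u-\sigma^{1/2}\|_2^2\leq\|\rho^{1/2}-\zeta^{1/2}\|_2^2\leq\|\rho-\zeta\|_1\leq\|\rho-\sigma\|_1.
$$
Consider the state
$$
\Theta^k=|u\rangle\langle u|+\frac{(\rho-uu^*)\otimes(\sigma-u^*u)^{\top}}{1-\|u\|_2^2},
$$
where the second term is omitted if $\|u\|_2=1$. It satisfies
\begin{equation}\label{coupling}
\Theta^k_{AB}=\rho,\qquad\Theta^k_C=\Psi^k_C,\qquad\lim_{k\rightarrow+\infty}\|\Theta^k-\Psi^k\|_1=0.
\end{equation}

2) For a state $\xi$ of a system $AZ$ with $H(\xi_A)<+\infty$, the conditional entropy is $H(A|Z)_\xi=H(\xi_A)-I(A\!:\!Z)_\xi$. Extend the entropy and the conditional entropy to positive trace class operators by homogeneity. By \cite[Lemma 3]{Sh-sq}, for any projector $P$ on $\HH_A$,
\begin{equation}\label{trunc}
\bigl|H(A|Z)_\xi-H(A|Z)_{P\xi P}\bigr|\leq H(\xi_A)-H(P\xi_AP).
\end{equation}
If $P$ has finite rank, the Alicki--Fannes inequality \cite{AF,Win} shows that the function $\xi\mapsto H(A|Z)_{P\xi P}$ is uniformly continuous, with a modulus of continuity independent of $Z$.

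Let $\varepsilon_k$ be the supremum, over all channels $\Gamma$ from $C$ to an arbitrary system $Z$, of
$$
\bigl|H(A|Z)_{\mathrm{Id}\otimes\Gamma(\Theta^k_{AC})}-H(A|Z)_{\mathrm{Id}\otimes\Gamma(\Psi^k_{AC})}\bigr|.
$$
The $A$-marginals of these two states are $\rho_A$ and $\rho^k_A$. For $P$ of finite rank we have $H(P\rho^k_AP)\rightarrow H(P\rho_AP)$, and by assumption $H(\rho^k_A)\rightarrow H(\rho_A)$. So (\ref{coupling}) and (\ref{trunc}) imply
$$
\limsup_{k\rightarrow+\infty}\varepsilon_k\leq2\bigl[H(\rho_A)-H(P\rho_AP)\bigr].
$$
Taking for $P$ the projectors onto growing finite sets of eigenvectors of $\rho_A$, we conclude that $\varepsilon_k\rightarrow0$.\smallskip

3) Fix $k$ and $n$. A finite optimal decomposition of $(\rho^k)^{\otimes n}$ is produced from its purification $(\Psi^k)^{\otimes n}$ by a measurement on $C_1\dots C_n$ with finitely many outcomes. Apply this measurement to the state $(\Theta^k)^{\otimes t}\otimes(\Psi^k)^{\otimes(n-t)}$, record the outcome in a classical register $Y$, and put
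$$
h_t=H(A_1\dots A_n|Y),\qquad t=0,\dots,n.
$$
All entropies of subsystems of $A_1\dots A_nY$ are finite. By construction $h_0=E_F((\rho^k)^{\otimes n})$. For $t=n$ the conditional states of the $n$ pairs average to $\rho^{\otimes n}$. Hence $h_n\geq E_F(\rho^{\otimes n})$, by convexity of $E_F$ and the bound $E_F(\tau)\leq H(\tau_A)$.

To compare $h_t$ with $h_{t-1}$, let $Z$ consist of $Y$ and all the $A_i$ with $i\neq t$. The two states of $A_tZ$ are the images of $\Theta^k_{AC}$ and $\Psi^k_{AC}$ under one and the same channel from $C_t$ to $Z$. By (\ref{coupling}) they have equal marginals on $Z$. In the identity
$$
H(A_1\dots A_n|Y)=H(A_t|Z)+H(Z)-H(Y)
$$
the last two terms are therefore the same for both states. It follows that $|h_t-h_{t-1}|\leq\varepsilon_k$.

Summing over $t$ gives $E_F(\rho^{\otimes n})\leq E_F((\rho^k)^{\otimes n})+n\varepsilon_k$. Thus $E_C(\rho)\leq E_C(\rho^k)+\varepsilon_k$, and the assertion follows from step 2. $\square$

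\end{document}
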